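# A Skolem–Mahler–Lech theorem with a polylogarithmic exceptional set for all holonomic sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the zero set of any holonomic sequence in characteristic zero is a union of finitely many arithmetic progressions and a set with $O((\log N)^C)$ elements up to $N$. The exponent depends only on the order of the recurrence. A polylogarithmic bound also holds uniformly over all intervals of length $N$. Previously the exceptional set was known in general to have Banach density zero.

## 1. Introduction

Let $K$ be a field of characteristic zero. A sequence $f:\mathbb N\to K$ is *holonomic* if, for all large $n$,
$$\sum_{j=0}^dP_j(n)f(n+j)=0,\qquad P_j\in K[x],\quad P_0P_d\ne0. \tag{1}$$
Rubel [Ru] asked whether the zero set of $f$ is always a union of finitely many arithmetic progressions and a finite set. For constant coefficients this is the Skolem–Mahler–Lech theorem.

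**Previous results.**

- Bell, Burris and Yeats [BBY] answered yes when $P_0$ and $P_d$ are constant. For integer sequences with $P_d=1$, they noted that it suffices for $P_0$ to have no root modulo infinitely many primes. Wibmer [Wi] reproved their theorem and showed that Rubel's question is equivalent to a case of the dynamical Mordell–Lang conjecture. Other special cases appear in [BL, GX, Le].
- For an arbitrary recurrence, the exceptional set has density zero. This is due to Bézivin [Be], under a regularity assumption, and to Methfessel [Me]. Bell, Ghioca and Tucker [BGT] obtained Banach density zero; see also [Xi]. To my knowledge this is the best general result. The stronger sparsity theorems of [BGKT, Ya] concern other classes of dynamical systems.

Our main theorem makes no assumption on the recurrence.

**Theorem A.** *Let $f$ satisfy (1). Then $\{n:f(n)=0\}$ is a union of finitely many infinite arithmetic progressions and a set $\mathcal E$ such that, for $N\ge2$:*

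1. *$\#(\mathcal E\cap[0,N])=O_f((\log N)^{C_d})$, where $C_d$ depends only on $d$;*
2. *$\#(\mathcal E\cap[M,M+N])=O_f((\log N)^{C_f})$ uniformly in $M\ge0$, where $C_f$ depends only on $f$.*

Thus the known bounds $o(N)$ become powers of $\log N$. For example, a holonomic sequence that vanishes at every square, or on any set with $\gg N^\varepsilon$ elements up to $N$, must vanish on an infinite arithmetic progression. Polynomials in holonomic sequences are holonomic. So the same description holds for the times at which a well-defined orbit of $(x,v)\mapsto(x+1,A(x)v)$, with $A\in\mathrm{GL}_d(K(x))$, meets a subvariety. The exponents then depend also on the subvariety.

We do not prove that $\mathcal E$ is always finite, so Rubel's question remains open. We do prove finiteness for a class containing both the theorem and the remark of [BBY]. This complement uses their $p$-adic method.

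**Theorem B.** *Let $\mathcal A$ be the set of roots of $P_0P_d$ that are algebraic over $\mathbb Q$. If some element of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ fixes no element of $\mathcal A$, then $\mathcal E$ can be taken finite.*

**Method.** Asymptotic expansions turn zeros of $f$ into integer points very close to an analytic hypersurface. An interpolation determinant with multiplicities places these points on algebraic curves of polylogarithmic degree. The recurrence itself then shows that no such curve carries many of them.

This follows the strategy of Bombieri–Pila [BP] and Pila–Wilkie [PW]. Polylogarithmic and approximate versions of that strategy are due to Binyamini–Novikov [BN] and Habegger [Ha]. Mangoubi and Weller Kadets [MW] applied point counting to Legendre polynomials. Our expansions generally diverge, and we prove the required counting statements directly.

We write $e(z)=\exp(2\pi\mathrm iz)$. Heights are absolute logarithmic Weil heights. Besides textbook results, Theorem A uses the formal theory recalled in §2 and three facts.

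- **(F1)** [Ba, Theorem 3.1] If $\theta$ is algebraic and not a root of unity, then $|\theta^h-1|\ge h^{-c(\theta)}$ for all $h\ge2$.
- **(F2)** [NW, Theorem 2] If $0\ne P\in\mathbb Z[X]$ has degree at most $D$ and length at most $H$, where $H\ge3$, then $\log|P(\pi)|\ge-2\cdot10^6D(\log H+D\log D)(1+\log D)$.
- **(F3)** [Ch] On a complex affine variety of pure dimension $s$ and degree $\delta$, the polynomials of degree at most $D$ span a space of dimension at most $\delta\binom{D+s}{s}$.

## 2. Formal solutions and nondegeneracy

Let $\sigma$ be the shift $x\mapsto x+1$. Let $L=\sum_{j=0}^dP_j\sigma^j$, with $P_j\in\mathbb C[x]$ and $P_0P_d\neq0$. By the formal theory of difference equations [Bi, Pr], there are an integer $r\ge1$ and formal solutions $\hat f_i=e^{\phi_i}\hat g_i$, $1\le i\le d$, with nonzero Casoratian $\det(\hat f_i(x+j))_{0\le j<d}$, where
$$\phi_i=\mu_i(x\log x-x)+x\log\lambda_i+\sum_{0<j<r}a_{ij}x^{j/r},\qquad
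\hat g_i=x^{\rho_i}\sum_{l\ge0}p_{il}(\log x)x^{-l/r}. \tag{2}$$
Here $\mu_i\in r^{-1}\mathbb Z$, $\lambda_i\in\mathbb C^\times$, $a_{ij},\rho_i\in\mathbb C$, and the $p_{il}$ are polynomials of bounded degree. The ratio $e^{\phi_i(x+1)-\phi_i(x)}$ is a convergent Laurent series in $x^{-1/r}$ with leading term $\lambda_ix^{\mu_i}$.

For an operator $\sum b_j\sigma^j$ and $\mu\in\mathbb Q$, define the characteristic polynomial $\chi_\mu=\sum\operatorname{lc}(b_j)T^j$, summed over the $j$ that maximize $\deg b_j+\mu j$. It is multiplicative in the operator, since $\sigma$ preserves leading terms. By the Newton polygon, the total number of nonzero roots of all the $\chi_\mu$ is the difference between the largest and smallest powers of $\sigma$ that occur.

Let $W_i$ be the Casoratian of $\hat f_1,\dots,\hat f_i$, with $W_0=1$. Over $\mathbb C(\log x)((x^{-1/r}))$ we have the usual factorization
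$$L=P_d(\sigma-R_d)\cdots(\sigma-R_1),\qquad R_i=\frac{\sigma(W_i/W_{i-1})}{W_i/W_{i-1}}=\lambda_ix^{\mu_i}+\cdots.$$
Hence the nonzero roots of $\chi_\mu(L)$ are the $\lambda_i$ with $\mu_i=\mu$, counted with multiplicity.

Call $\lambda_i/\lambda_j$ a *ratio* of $L$ if $\mu_i=\mu_j$. Call $L$ *nondegenerate* if each ratio equals $1$, or has modulus different from $1$, or is algebraic and not a root of unity. In that case (F1) gives
$$|\zeta-\theta|\ge h^{-O(1)} \tag{3}$$
for every ratio $\theta$ and every root of unity $\zeta$ of order $h\ge2$.

Let $\mathbf r_j\in\mathbb C(x)^d$ be the coefficient row of the remainder of $\sigma^j$ on right division by $L$. Every solution satisfies
$$f(x+j)=\mathbf r_j(x)\,(f(x),\dots,f(x+d-1))^T.$$

**Lemma 1.** *To prove Theorem A, it suffices to prove its two bounds for the entire zero set of a complex solution, not eventually zero, of a nondegenerate operator of order at most $d$.*

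*Proof.* The values of $f$, the coefficients of (1), and the characteristic roots lie in a finitely generated field. Write it as $\mathbb Q(W)$, where $W$ is a smooth affine variety on which the ratios are regular.

The points of $W(\mathbb C)$ lying on no proper $\mathbb Q$-subvariety give embeddings of this field in $\mathbb C$. A transcendental ratio is nonconstant on every component of $W(\mathbb C)$, so it has modulus $1$ only on a nowhere dense set. By Baire's theorem, there is an embedding under which no transcendental ratio has modulus $1$.

Let $q$ be a common multiple of the orders of the ratios that are roots of unity. Take the least $d'\le d$ for which $\mathbf r_0,\mathbf r_q,\dots,\mathbf r_{qd'}$ are dependent. For each residue $c$, this relation gives an operator $L'$ of order $d'$ that annihilates $f(qn+c)$ and all the $\hat f_i(qx+c)$.

These formal solutions again have the form (2), with parameters $q\mu_i$ and $q^{q\mu_i}\lambda_i^q$. By minimality, the matrix $(\hat f_i(qx+c+qj))_{j<d'}$ has rank $d'$. So $d'$ of them have nonzero Casoratian, which also forces the trailing coefficient of $L'$ to be nonzero. The ratios of $L'$ are $q$-th powers of ratios of $L$, so $L'$ is nondegenerate. The classes on which $f$ is eventually zero supply the progressions. ∎

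Let $\mathbf s_0,\dots,\mathbf s_{d^2-1}$ be the polynomial rows obtained by multiplying $\mathbf r_0,\dots,\mathbf r_{d^2-1}$ by one common denominator.

**Lemma 2.** *Let $L$ be nondegenerate and $N\ge2$. Let $\zeta_1,\dots,\zeta_p$ be distinct $h$-th roots of unity, with $h\le N$. Form the square matrix with rows $(\zeta_1^j\mathbf s_j,\dots,\zeta_p^j\mathbf s_j)$, where $j$ runs over $dp$ consecutive integers in $[0,d^2)$. Its determinant, a polynomial in $x$, has a coefficient of modulus at least $N^{-O_L(1)}$.*

*Proof.* First let the $\zeta_a$ be any complex numbers with
$$\Theta:=\prod_a\zeta_a\prod_{a\ne b}\ \prod_{\mu_i=\mu_{i'}}(\zeta_a\lambda_i-\zeta_b\lambda_{i'})\ne0.$$
Suppose the determinant vanishes identically. A relation among the rows gives a nonzero operator $L^*=\sum b_j\sigma^j$ such that each $\sum b_j\zeta_a^j\sigma^j$ is a left multiple of $L$. Thus $\chi_\mu(L)(T/\zeta_a)$ divides $\chi_\mu(L^*)(T)$ for all $a$ and $\mu$. Since $\Theta\ne0$, the polynomials $\chi_\mu(L^*)$ have at least $dp$ nonzero roots in total. But they have at most $dp-1$, a contradiction.

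The coefficients of the determinant are polynomials in the $\zeta_a$. By the Nullstellensatz, a power of $\Theta$ lies in the ideal they generate. For the given roots of unity, (3) yields $|\Theta|\ge N^{-O(1)}$, and the lemma follows. ∎

## 3. Holomorphic approximations

From now on, $N$ is large in terms of $L$ and the solutions (2), and implied constants may depend on these data. The notation $O_d$ indicates dependence on $d$ only. Put
$$\ell=\log N,\qquad \Omega_N=\{x\in\mathbb C:|x-3N/2|\le N\}.$$

**Lemma 3.** *There are $\kappa_0,\kappa>0$ such that the truncations $g_{i,N}$ of $\hat g_i$ to the terms with $l<N^{\kappa_0}$ have the following properties.*

*(a) On $\Omega_N$, the matrix $G_N(x)=\big(e^{\phi_i(x+j)-\phi_i(x)}g_{i,N}(x+j)\big)_{0\le j<d,\,1\le i\le d}$ and its inverse have entries of modulus at most $N^{O(1)}$.*

*(b) On $\Omega_N$, $|e^{-\phi_i}L(e^{\phi_i}g_{i,N})|\le e^{-N^\kappa}$.*

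*(c) The sequences solving $L$ for large $n$ have a basis $f_1,\dots,f_d$, independent of $N$, such that $|e^{-\phi_i(n)}f_i(n)-g_{i,N}(n)|\le e^{-N^\kappa}$ for $N\le n\le2N$.*

*Proof.* Fix $i$ and omit it from the notation. Put $t=x^{-1/r}$ and $\Delta=\sigma-1$. After multiplication by a power of $t$, the operator $e^{-\phi}Le^\phi$ becomes $\tilde L=\sum_jb_j(t)x^j\Delta^j$, where the $b_j$ are holomorphic at $0$ and do not all vanish there.

Let $\partial$ denote differentiation on the polynomials of degree at most $\max_l\deg p_l$. Then
$$\tilde L\big(x^sp(\log x)\big)=x^s\sum_{l\ge0}t^l\,(C_l(s)p)(\log x),$$
where
$$\sum_lC_l(s)t^l=\sum_jb_j(t)t^{-rj}\sum_{h=0}^j(-1)^{j-h}\binom jh(1+ht^r)^{s+\partial}.$$
The right side is holomorphic at $t=0$. We have $C_0(s)=I(s+\partial)$, where $I(s)=\sum_jb_j(0)s(s-1)\cdots(s-j+1)$ is a nonzero polynomial. So $C_0(s)^{-1}$ is bounded for large $|s|$.

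Cauchy's estimate on $|t|=\varepsilon/(1+|s|)$, for a small fixed $\varepsilon$, gives $\|C_l(\rho-a/r)\|\le(a+2)^{c(l+1)}$ for some constant $c$. The formal equation reads $\sum_{a+l=n}C_l(\rho-a/r)p_a=0$. Induction therefore gives $\|p_n\|\ll(n+2)^{(2c+1)n}$.

Choose $\kappa_0$ small. Then, near $\Omega_N$ and for $l\le(3N)^{\kappa_0}$, the $l$-th term of $\hat g$ is at most $N^{O(1)-l/(2r)}$. In $\tilde Lg_N$, the terms $x^\rho t^{a+l}C_l(\rho-a/r)p_a$ with $a+l<N^{\kappa_0}$ cancel, and each remaining term is at most $N^{O(1)-(a+l)/(2r)}$. This proves (b) and the bound for $G_N$. It also shows that $\det G_N$ is asymptotic to the leading term of the corresponding nonzero formal determinant. This proves (a).

For (c) we use Levinson's argument. Substitute $\mathbf w(n)=G_n(n)^{-1}(f(n+j))_{j<d}$. By the estimates above, the recurrence becomes
$$\mathbf w(n+1)=\big(\operatorname{diag}(e^{\Delta\phi_j(n)})+O(e^{-n^{2\kappa_1}})\big)\mathbf w(n)$$
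for some $\kappa_1>0$. Seek a solution $\mathbf w(n)=e^{\phi_i(n)}(\mathbf e_i+e^{-n^{\kappa_1}}\mathbf u(n))$. The equations for $\mathbf u$ are
$$u_j(n+1)=\vartheta_j(n)u_j(n)+\varepsilon_j(n,\mathbf u(n)),\qquad \vartheta_j=\exp\Delta(\phi_j-\phi_i+x^{\kappa_1}),$$
where $\varepsilon_j$ is affine in $\mathbf u$ with coefficients $O(n^{-2})$.

Each $|\vartheta_j(n)|$ is eventually at most $1$ or eventually at least $1$. Apply variation of constants, summing forward from $n_0$ in the first case and backward from infinity in the second. All resulting kernels have modulus at most $1$. For large $n_0$ this defines a contraction on bounded sequences, so a bounded solution $\mathbf u$ exists.

The $d$ solutions obtained are independent, since $e^{-\phi_i}\mathbf w\to\mathbf e_i$. They satisfy (c) for small $\kappa$, because $|g_{i,n}(n)-g_{i,N}(n)|\le e^{-N^{\kappa_0}}$ for $N\le n\le 2N$. ∎

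## 4. The main estimate and the deduction of Theorem A

Suppose that $\phi_1,\dots,\phi_k$ have the same real part on $(0,\infty)$. Then
$$\psi_i=(\phi_i-\phi_1)/(2\pi\mathrm i)$$
is a real polynomial in $x^{1/r}$ of degree at most $r$.

**Proposition 4.** *For each $d$ there is $B=B(d)\ge2$ with the following property. Let $L$ be nondegenerate of order at most $d$, and let $\phi_1,\dots,\phi_k$ be as above. For all large $N$ and all $c_1,\dots,c_k\in\mathbb C$ with $\max|c_i|=1$, at most $\ell^B$ integers $n\in[N,2N]$ satisfy*
$$\Big|\sum_{i=1}^kc_i\,g_{i,N}(n)\,e(\psi_i(n))\Big|\le\exp(-\ell^B). \tag{4}$$

*Proof of Theorem A from Proposition 4.* Let $f=\sum c_if_i$ be as in Lemma 1. Among the indices with $c_i\ne0$, let $1,\dots,k$ be those for which $\operatorname{Re}\phi_i$ is eventually largest. Scale $f$ so that $\max_{i\le k}|c_i|=1$.

The other indices with $c_i\neq0$ satisfy $\operatorname{Re}(\phi_1-\phi_i)(n)\gg n^{1/r}$. By Lemma 3, at each zero of $f$ in $[N,2N]$ the left side of (4) is at most $\exp(-N^{\kappa'})$, for some $\kappa'>0$. Summing over dyadic intervals proves part 1, with $C_d=B(d)+1$.

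For part 2, we may take $M$ integral and $N$ large. Suppose first that $\log M\ge\ell^2$, so that $N\le M^{1/(2r)}$. Write $\psi_i=t_ix+\psi_i^*$, where $\psi_i^*$ contains the lower powers of $x$. Then $e(t_i)=\lambda_i/\lambda_1$. Set
$$H_\theta(x)=\sum_{i\le k,\ e(t_i)=\theta}c_i\,g_{i,M}(x)\,e(\psi_i^*(x)).$$
On $|x-M|\le M^{1/r}/2$ we have $\operatorname{Im}\psi_i^*=O(1)$, and hence $|H_\theta|\le M^{O(1)}$. By Lemma 3(a), $\max_{j<d}|H_1(M+j)|\ge M^{-O(1)}$.

Let $p_\theta$ be the Taylor polynomial of $H_\theta$ at $M$ of degree less than $b$. Its error on $[M,M+N]$ is at most $M^{O(1)}(2M^{-1/(2r)})^b$. Thus, for a large $b$ depending only on $f$, every zero $n\in[M,M+N]$ satisfies
$$\Big|\sum_\theta\theta^np_\theta(n)\Big|\le M^{-2}\max_{j<d}|p_1(M+j)|,\qquad p_1\neq0.$$
Put $n'=n-M+N\in[N,2N]$ and write the sum as $\sum c_{\theta,a}(n')^a\theta^{n'}$. Its modulus at a zero is at most $M^{-1}\max|c_{\theta,a}|$.

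If $\log M\ge\ell^{B(db)}$, apply Proposition 4 to the nondegenerate operator $\prod_\theta(\sigma-\theta)^b$, with solutions $x^a\theta^x$. It gives at most $\ell^{B(db)}$ zeros. For all smaller $M$, part 1 applied to $[0,M+N]$ gives $O(\ell^{B(db)C_d})$ zeros. ∎

## 5. A quantitative independence lemma

**Lemma 5.** *Given $k,b\ge1$, there are $A,C$ with the following property. Let $\nu_1,\dots,\nu_k\in u\mathbb C[[u]]$. Suppose their coefficients up to order $A$ have height at most $S$ and lie in a number field of degree at most $S$. Let $p_1,\dots,p_k\in\mathbb C[u]$ have degree less than $b$, and suppose the coefficients of $\sum p_i\,e(\nu_i)$ up to order $A$ have modulus at most $\eta$. Then, for every $v\in\mathbb C$, the coefficients of*
$$\sum_{i:\ \nu_i'(0)=v}p_i$$
*have modulus at most $\eta\exp(CS^5)$.*

*Proof.* Put $\Lambda=2k^2b^2$ and $A=\Lambda^{k^2}$, and truncate the $\nu_i$ after order $A$. There are fewer than $k^2$ numbers $\operatorname{ord}(\nu_i-\nu_j)$ with $i<j$. So for some $l\in\{1,\Lambda,\dots,\Lambda^{k^2-1}\}$, none of them lies in $(l,\Lambda l]$.

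Group the $\nu_i$ by congruence modulo $u^{l+1}$. Members of a group agree modulo $u^{\Lambda l+1}$, and the grouping refines the partition by $\nu_i'(0)$. Renumber so that $\nu_1,\dots,\nu_t$ represent the groups, and let $\tilde p_j$ be the sum of the $p_i$ in group $j$. It suffices to bound the $\tilde p_j$, given that the coefficients of $\sum\tilde p_je(\nu_j)$ up to order $\Lambda l$ are at most $\eta$.

The Wronskian of the functions $u^ae^{\tau\nu_j}$, for $a<b$ and $j\le t$, equals $e^{b\tau\sum\nu_j}W(\tau,u)$ with $W\in\overline{\mathbb Q}[\tau,u]$. To evaluate it at $u_0$, we may replace $u^a$ by $(u-u_0)^a$. After removing the exponential, the $n$-th derivative at $u_0$ is zero for $n<a$. Otherwise its leading term in $\tau$ is $\frac{n!}{(n-a)!}(\tau\nu_j'(u_0))^{n-a}$.

The leading coefficient of $W$ in $\tau$ is therefore a confluent Vandermonde determinant, equal to a nonzero constant times
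$$\prod_{i<j\le t}(\nu_i'-\nu_j')^{b^2}.$$
This has order less than $k^2b^2l$ at $u=0$. Since $\pi$ is transcendental, so does $W(2\pi\mathrm i,u)$.

If a nontrivial combination of the $u^ae(\nu_j)$ had order greater than $\Lambda l$, their Wronskian would have order greater than $\Lambda l-kb\ge k^2b^2l$. Hence the matrix of their coefficients up to order $\Lambda l$ has rank $tb$.

The entries of this matrix are at most $\exp O(S^2)$. A nonzero maximal minor is a polynomial in $\pi$ of bounded degree, whose coefficients have height $O(S)$ and lie in a field of degree at most $2S$. Clear denominators and take the norm. This gives a nonzero integer polynomial of degree $O(S)$ and length $\exp O(S^3)$. By (F2) and the trivial upper bounds for the other conjugates, the minor has modulus at least $\exp(-O(S^5))$. Cramer's rule finishes the proof. ∎

## 6. Proof of Proposition 4

### 6.1. Integer points and triangular systems

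We may assume that $L$ has order $d$. Renumber so that $|c_1|=1$; this does not change the modulus in (4). Write $g_i=g_{i,N}$ and $w_i(x)=c_ig_i(x)e(\psi_i(x))$. Introduce variables $m_2,\dots,m_k$, set $m_1=0$, and define
$$F(x,m)=\sum_{i=1}^kc_ig_i(x)\,e(\psi_i(x)-m_i).$$
For an integer $n\in[N,2N]$, let $z(n)\in\mathbb Z^k$ be the point with $x=n$ and with $m_i$ a nearest integer to $\psi_i(n)$. Its coordinates are $O(N)$, and $F(z(n))=\sum w_i(n)$.

Below, $S$ is a fixed power of $\ell$ with $S\ge\ell$. Constants depending on $L$ can therefore be absorbed into $S^{O_d(1)}$. An integer polynomial has *size at most $S$* if its degree is at most $S$ and its coefficients have modulus at most $e^S$.

A *system of size $S$* consists of polynomials $U_1,\dots,U_l\in\mathbb Z[x,m_2,\dots,m_k]$ of size at most $S$, and distinct *bound variables* $b_1,\dots,b_l\in\{m_2,\dots,m_k\}$, such that $U_j$ does not involve $b_1,\dots,b_{j-1}$. The other $s=k-l$ variables, which include $x$, are *free*.

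A point is *regular* if $U_j=0$ and $\partial U_j/\partial b_j\ne0$ there for every $j$. Let $V$ be the Zariski closure of the regular points. Let $V'$ be the closure of the points $(\xi,m)$ for which $(\xi^r,m)$ is regular. Both have pure dimension $s$, and by Bézout's inequality their degrees are at most $S^l$ and $(rS)^l$ respectively.

Let $z$ be a regular point whose free coordinates are integers of modulus $O(N)$. Add $u$ to one free coordinate and keep the other free coordinates fixed. The system determines an analytic arc through $z$, with two properties.

- **(A1)** Its Taylor coefficients up to any fixed order lie in a number field of degree at most $S^d$ and have height at most $S^{O_d(1)}$.
- **(A2)** If $z=z(n)$, the arc is holomorphic on a disc $|u|\le\exp(-S^{O_d(1)})$, on which each coordinate moves by at most $1/2$.

For (A1), solve $U_l,\dots,U_1$ successively. Each bound coordinate is a root of a nonzero polynomial of degree at most $S$ whose coefficients are polynomials in the coordinates already found. This bounds the degree and height of $z$. By implicit differentiation, each Taylor coefficient of fixed order is the value at $z$ of a quotient of polynomials of size $O(S)$.

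For (A2), the Jacobian determinant in the bound variables is a nonzero integer at $z(n)$. The first and second derivatives of the $U_j$ are at most $\exp(S^3)$ on the unit polydisc about $z(n)$. The contraction proof of the implicit function theorem then gives the stated radius.

In the next two lemmas, $X$ is a set of integers in $[N,2N]$ such that, for all $n\in X$:

- **(i)** $z(n)$ is regular for one given system of size $S$;
- **(ii)** $|\sum_{i\in I}w_i(n)|\ge e^{-S}$ for every proper subset $I\subset\{1,\dots,k\}$ containing $1$;
- **(iii)** $|F(z(n))|\le\exp(-S^{C_0})$.

Here $C_0$ is sufficiently large in terms of $d$. The exponents $O_d(1)$ below do not depend on $C_0$.

### 6.2. Lowering the dimension

**Lemma 6.** *If $s\ge2$, some nonzero integer polynomial in the free variables, of size $S^{O_d(1)}$, vanishes at $z(n)$ for all $n\in X$.*

*Proof.* **Step 1: circles on which $F$ is not small.** Choose a free variable $m_{i_0}$, and let $\gamma_n(u)$ be the arc through $z(n)$ obtained by varying it. Then
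$$F(\gamma_n(u))=\sum_iw_i(n)e(-\nu_i(u)),\qquad \nu_i(0)=0,\quad \nu_1=0,\quad \nu_{i_0}=u.$$
The set $\{i:\nu_i'(0)=0\}$ is proper and contains $1$. By (ii), (A1) and Lemma 5 with $b=1$, some Taylor coefficient of order at most $A$ has modulus at least $\exp(-S^{O_d(1)})$. By (iii), it is not the constant coefficient. So it is also a coefficient of
$$h_n(u)=F(\gamma_n(u))-F(z(n)).$$

We use an elementary observation. Suppose $h$ is holomorphic with $|h|\le1$ on the unit disc, and its Taylor polynomial $p$ of order $A$ has a coefficient of modulus at least $\varepsilon$. For $\delta\le1/2$, choose a radius in $[\delta/2,\delta]$ at distance $\gg_A\delta$ from the moduli of the roots of $p$. Factoring $p$ gives $|p|\gg_A\varepsilon\delta^A$ on this circle, whereas $|h-p|\le2\delta^{A+1}$. If $\delta$ is a small multiple of $\varepsilon$, then $|h|\gg_A\varepsilon^{A+1}$ on the circle.

Apply this to $h_n$ after rescaling. We obtain an integer $E$, with $\ell^2\le E\le S^{O_d(1)}$, and circles $\Gamma_n$ about $0$ inside the discs of (A2), such that
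$$e^{-E}\le|h_n|\le e^E\quad\text{on }\Gamma_n.$$

**Step 2: an integer determinant.** Put
$$T=\lceil S^{3d+1}\rceil,\qquad D=ET,\qquad H=\lceil D\ell^2\rceil.$$
Let $Q_1,\dots,Q_{D^s}$ be the monomials in the free variables of degree less than $D$ in each. Suppose they are linearly independent on $z(X)$. Choose $X_0\subset X$ with $D^s$ elements and $\det(Q_j(z(n)))_{j,\,n\in X_0}\ne0$.

For $0\le a,a'<T$ and $n\in X_0$, define
$$\mathcal M_{(a,j),(a',n)}=\frac1{2\pi\mathrm i}\oint_{\Gamma_n}h_n(u)^{a-a'}Q_j(\gamma_n(u))\,\frac{du}u.$$
Since $h_n(0)=0$, this entry is $0$ for $a>a'$ and is $Q_j(z(n))$ for $a=a'$. So $\mathcal M$ is block triangular and $\det\mathcal M$ is a nonzero integer. Its entries are at most $e^{O(D\ell)}$.

**Step 3: approximation by a matrix of low rank.** Use the coordinates $x$ and $y_i=\psi_i(x)-m_i$ for $2\le i\le k$. On the polydisc $x\in\Omega_N$, $|y_i|\le2$, the function $F^aQ_j$ is holomorphic and at most $e^{O(D\ell)}$. All the arcs lie in the concentric polydisc with half these radii. There, the Taylor polynomial $\Phi_{aj}$ of total degree less than $H$ approximates $F^aQ_j$ within $e^{O(D\ell)-H/2}$.

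Define $\mathcal M'$ by replacing $h_n^a\,Q_j(\gamma_n)$ with $\Phi_{aj}(\gamma_n)$ in the integral, keeping the factor $h_n^{-a'}$. We may assume $S^{C_0}\ge H$. Then (iii) shows that the entries of $\mathcal M-\mathcal M'$ are at most $e^{O(D\ell)-H/2}$.

Each $\Phi_{aj}$ is a polynomial of degree at most $rH$ in $(x^{1/r},m)$. The corresponding row of $\mathcal M'$ depends linearly on its restriction to $V'$. By (F3),
$$\operatorname{rank}\mathcal M'\ll S^dH^s\ll S^{3d}D^s.$$
For large $N$ this is at most $TD^s/2$, half the size of the matrix.

Thus at least half the singular values of $\mathcal M$ are at most $e^{O(D\ell)-H/2}$, and all are at most $e^{O(D\ell)}$. Since $H\ge D\ell^2$, their product is less than $1$. This contradicts Step 2.

The monomials are therefore dependent on $z(X)$. Cramer's rule gives an integer relation whose coefficients are minors of the matrix of their values. These minors are at most $\exp(S^{O_d(1)})$. ∎

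### 6.3. Points on a curve

**Lemma 7.** *If $s=1$, then $|X|\le S^{O_d(1)}$.*

*Proof.* **Step 1: a disc containing many points.** Here $V$ is a curve, and $x$ is a local coordinate at its regular points. Primes will denote derivatives in $x$. Let $\Sigma\subset\mathbb C$ consist of the values of $x$ over which:

- $V$ has a nonregular point or a branch going to infinity;
- some $m_i''-m_j''$ has an isolated zero on $V$; or
- some $\psi_i-m_i\pm1$ has an isolated zero on $V'$.

These functions are rational of degree $O(S)$, so Bézout's inequality gives $|\Sigma|\le S^{O_d(1)}$. Outside $\Sigma$, the curve $V$ is an unramified covering of the $x$-line with at most $S^d$ sheets.

Let $J=\lceil S^c\rceil$, where $c\ge2$ will be chosen in terms of $d$. Suppose that $|X|\ge JS^{c'}$, with $c'$ large in terms of $d$. We derive a contradiction.

Discard the $n$ at distance less than $1$ from $\Sigma$. Sort the others by the largest power of two $R\le\min(\operatorname{dist}(n,\Sigma),N/4)$. There are $O(\ell)$ values of $R$. For each, the corresponding $n$ lie in $O(|\Sigma|+1)$ intervals of length $R/20$. So one such interval contains at least $JS^d$ of them.

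The discs of radius $R$ about these integers have a star-shaped union that avoids $\Sigma$. Hence $J$ of the points, say $z(n_0),\dots,z(n_{J-1})$, lie on one holomorphic sheet $x\mapsto(x,m(x))$ over $|x-n_0|<R$. Note that $R/20\ge J-1$. The $m_i(x)$ are real for real $x$, because their Taylor coefficients at $n_0$ are rational.

**Step 2: $F$ is very small on this sheet.** Each $\psi_i-m_i$ omits the values $\pm1$ on the disc and has modulus at most $1/2$ at its centre. By Schottky's theorem, it is $O(1)$ on $|x-n_0|\le R/2$. So $h(x)=F(x,m(x))$ is at most $N^{O(1)}$ there.

Apply Lagrange interpolation at the distinct integers $n_j$, with Hermite's integral remainder on $|x-n_0|=R/2$. Provided $S^{C_0}\ge J^2$, we get
$$|h(x)|\le JN^J\exp(-S^{C_0})+N^{O(1)}(2/9)^J\le e^{-J}\qquad(|x-n_0|\le R/20).$$

Put $Y_i(x)=c_ie^{\phi_i(x)-\phi_1(n_0)}g_i(x)$. On $|x-n_0|\le d^2$, we have $\operatorname{Im}m_i=O(1)$, and both $e^{\phi_i(x)-\phi_1(n_0)}$ and its inverse are at most $N^{O(1)}$. On this disc, therefore,
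$$\Big|\sum_ie(-m_i(x))Y_i(x)\Big|\le N^{O(1)}e^{-J}. \tag{5}$$

**Step 3: eliminating the $Y_i$.** Group the indices according to the function $m_i''$. Choose representatives $\tilde m_1,\dots,\tilde m_t$ among the $m_i$. By the definition of $\Sigma$, we can order them so that
$$\tilde m_1''<\dots<\tilde m_t''\quad\text{on }(n_0-R,n_0+R). \tag{6}$$

For $i$ in group $\alpha$, the difference $m_i-\tilde m_\alpha$ is an integer plus $a_i(x-n_0)$. It is also an integer at $n_1$. So $\zeta_i=e(-a_i)$ is a root of unity of order dividing $|n_1-n_0|\le N$.

Let $\mathbf Y_i(x)$ be the column $(Y_i(x+j))_{j<d}$. For each of the $p\le d$ pairs $(\alpha,\zeta)$ that occur, put
$$\mathbf v_{\alpha,\zeta}(x)=\sum_{i\text{ in group }\alpha,\ \zeta_i=\zeta}e(-a_i(x-n_0))\,\mathbf Y_i(x).$$
Let $|x-n_0|\le1$ and $0\le j<dp$. By Lemma 3(b), $Y_i(x+j)$ differs from $\mathbf r_j(x)\mathbf Y_i(x)$ by at most $N^{O(1)}e^{-N^\kappa}$. Since $J\le N^\kappa$, evaluating (5) at $x+j$ gives
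$$\Big|\sum_{\alpha,\zeta}e(-\tilde m_\alpha(x+j))\,\zeta^j\,\mathbf s_j(x)\,\mathbf v_{\alpha,\zeta}(x)\Big|\le N^{O(1)}e^{-J}.$$

These are $dp$ linear forms in the $dp$ coordinates of the $\mathbf v_{\alpha,\zeta}$. Let $\mathcal D(x)$ be their determinant. The vector $\mathbf v_{\alpha,\zeta}$ containing the index $1$ is $G_N(x)$ times a vector whose first entry has modulus at least $N^{-O(1)}$. By Lemma 3(a), its norm is at least $N^{-O(1)}$. Cramer's rule now gives
$$|\mathcal D(x)|\le N^{O(1)}e^{-J}\qquad(|x-n_0|\le1). \tag{7}$$

**Step 4: isolating one term of $\mathcal D$.** Let $p_\alpha$ be the number of distinct $\zeta$ in group $\alpha$. Laplace expansion gives
$$\mathcal D(x)=\sum_\beta q_\beta(x)\,e\Big(-\sum_j\tilde m_{\beta(j)}(x+j)\Big).$$
Here $\beta$ runs over the maps $\{0,\dots,dp-1\}\to\{1,\dots,t\}$ that take each value $\alpha$ exactly $dp_\alpha$ times. The polynomial $q_\beta$ has bounded degree. Up to sign, it is the product over $\alpha$ of the determinants with rows $(\zeta^j\mathbf s_j)_\zeta$, for $j\in\beta^{-1}(\alpha)$.

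Let $\beta_0$ be the nondecreasing map. It is the unique maximizer of $\sum_j\tilde m_{\beta(j)}'(n_0+j)$. Indeed, if $j<j'$ and $\beta(j)>\beta(j')$, exchanging these two values increases the sum by
$$\int_{n_0+j}^{n_0+j'}\big(\tilde m_{\beta(j)}''-\tilde m_{\beta(j')}''\big)\,dx,$$
which is positive by (6).

Apply Lemma 5 to $\mathcal D(n_0+u)$. The constant terms of the exponents are real, so they contribute factors of modulus $1$. By (A1) at the regular points $(n_0+j,m(n_0+j))$, the other relevant coefficients have height $S^{O_d(1)}$ and lie in one field of degree $S^{O_d(1)}$. By (7) and Cauchy's estimate, the lemma bounds all coefficients of $q_{\beta_0}(n_0+u)$ by
$$\exp(S^{O_d(1)}-J).$$
A bound of the same form follows for the coefficients of $q_{\beta_0}(x)$.

On the other hand, each fibre of $\beta_0$ consists of consecutive integers. So $q_{\beta_0}$ is, up to sign, a product of determinants covered by Lemma 2. Their degrees are bounded, so $q_{\beta_0}$ has a coefficient of modulus at least $N^{-O(1)}$. This is a contradiction once $c$ is large in terms of $d$. ∎

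### 6.4. Completion of the proof

We construct an exponent $B_k$, depending only on $d$ and $k$, by induction on $k$. Put $B_0=1$. By the inductive hypothesis applied to proper subsums, discarding at most $2^d\ell^{B_{k-1}}$ integers ensures (ii) for $S\ge\ell^{B_{k-1}}$. Start with the remaining solutions of (4), the empty system, and $S=\ell^{B_{k-1}}$.

If $s\ge2$, let $Q$ be the polynomial given by Lemma 6. Discard the at most $\deg Q$ integers $n$ for which $Q(n,\cdot)$ vanishes identically. For each other $n$, take a derivative of $Q$ in the free $m$-variables, of least order, that is nonzero at $z(n)$. It has the form $\partial U/\partial m_i$, where $U$ is a derivative of $Q$ and $U(z(n))=0$.

Append $U$ to the system, with bound variable $m_i$. The point $z(n)$ remains regular. There are $S^{O_d(1)}$ possible new systems, each of size $S^{O_d(1)}$ and with one fewer free variable.

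After $k-1$ rounds we have discarded $\ell^{O_d(1)}$ integers. The rest are distributed among $\ell^{O_d(1)}$ systems of size $\ell^{O_d(1)}$ with $s=1$. By Lemma 7, each carries $\ell^{O_d(1)}$ integers. Choose $B_k\ge2$ large enough that (4) implies (iii) at every stage and that $\ell^{B_k}$ bounds the total. This proves Proposition 4, and hence Theorem A. ∎

## 7. Proof of Theorem B

Let $\tau\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ fix no element of $\mathcal A$, and suppose (1) holds for $n\ge n_0$. Choose a finitely generated ring $R\subset\overline K$ containing the coefficients of (1), the roots of $P_0P_d$, the inverses of the leading coefficients of $P_0$ and $P_d$, and $f(n_0),\dots,f(n_0+d-1)$.

After enlarging $R$, the algebraic closure $k$ of $\mathbb Q$ in $\operatorname{Frac}R$ is Galois over $\mathbb Q$. After localizing, $\operatorname{Spec}R$ is smooth over some $\mathcal O_k[1/a]$, with geometrically irreducible fibres. We may also assume that every transcendental root of $P_0P_d$ is nonconstant on every fibre.

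By Chebotarev's theorem, there is an unramified prime $\mathfrak p$ of $k$, above a rational prime $p\nmid2a$, with Frobenius $\tau|_k$, at which $\tau\alpha-\alpha$ is a unit for all $\alpha\in\mathcal A$. Then $\alpha^p\not\equiv\alpha\pmod{\mathfrak p}$ for $\alpha\in\mathcal A$. Since the transcendental roots are nonconstant, the fibre over $\mathfrak p$ has a closed point at which no root of $P_0P_d$ takes a value in $\mathbb F_p$.

By smoothness, this point lifts to the integers $\mathcal O$ of a finite unramified extension of $\mathbb Q_p$. Choose a lift whose étale coordinates are algebraically independent. It gives an embedding $R\hookrightarrow\mathcal O$ under which $P_0(n)P_d(n)$ is a unit for every $n\in\mathbb Z$.

Let $\mathbf A(x)$ be the companion matrix of (1). For each integer $c$, the matrix $\mathbf A(c+pz)$ lies in $\mathrm{GL}_d(\mathcal O\langle z\rangle)$ and is congruent to $\mathbf A(c)$ modulo $p$. Put $b=p^2\,\#\mathrm{GL}_d(\mathcal O/p)$. Then the map
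$$(z,v)\longmapsto\big(z+b/p,\ \mathbf A(c+pz+b-1)\cdots\mathbf A(c+pz)\,v\big)$$
is congruent to the identity modulo $p$.

For odd $p$, the iterates of a restricted analytic map that is congruent to the identity modulo $p$ are given by restricted power series in the iteration number [Po]. Thus, for $c\ge n_0$, the function $n\mapsto f(c+bn)$ is given by an element of $\mathcal O\langle n\rangle$. By Strassman's theorem, it vanishes identically or has finitely many zeros. Taking $n_0\le c<n_0+b$ completes the proof. ∎
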